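# FILLING VOLUMES AND THE BOTTOM OF THE SPECTRUM IN HILBERT GEOMETRY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the filling functions of the Hilbert geometry of an arbitrary convex domain of $\mathbb R^n$, in all dimensions and up to factors depending only on $n$. They are governed by how closely an inscribed simplex can match a circumscribed one. It follows that Gromov's isoperimetric gap conjecture holds in Hilbert geometry: the optimal inequality is Euclidean below the rank and linear from the rank on. We also estimate the bottom of the spectrum from both sides, and show that it vanishes exactly when the domain degenerates projectively to a simplex. Finally, an example shows that the conjecture, stated with the asymptotic rank, fails for general proper CAT(0) spaces.

## Introduction

Linear isoperimetric inequalities are among the most robust signs of negative curvature, and one would like to read them off the shape of a convex domain. In the plane, results of Y. Benoist [Be] and of B. Colbois and C. Vernicos [CV1] achieve this.

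**Theorem 1.** *For the Hilbert geometry of a plane convex domain, the following are equivalent: it is Gromov hyperbolic; the bottom of its spectrum is positive; no triangle is a limit of projective images of the domain.*

From dimension three on, hyperbolicity still implies that the bottom of the spectrum is positive, but the converse fails [CV2]. Vernicos [Ve] proved that it vanishes exactly when the geometry is amenable. To our knowledge, the domains with this property have not been identified.

This is the top-dimensional case of a problem of M. Gromov [Gr, 6.B]. He conjectured that, in a cocompact space of nonpositive curvature, cycles of dimension at least the rank satisfy a linear isoperimetric inequality. Without cocompactness, the conjecture is usually stated with the asymptotic rank. The main known results are these.

- S. Wenger [W2] proved a sub-Euclidean inequality in great generality.
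- The linear inequality holds in symmetric spaces [Le], in homogeneous Hadamard manifolds [Is], and for cycles of controlled density [GL].
- In CAT(0) spaces of asymptotic rank two, exponents arbitrarily close to $1$ were obtained for spheres [DLPS], and for all cycles when the asymptotic Nagata dimension is finite [LSU].

We also recall an announcement by J. Peteranderl, which we have not been able to consult, of the linear inequality for CAT(0) spaces of finite asymptotic Nagata dimension. A Hilbert geometry, however, is CAT(0) only when the domain is an ellipsoid. We solve both problems for all Hilbert geometries, with no assumption of regularity or symmetry.

Let us fix the notation. A *convex domain* is a nonempty bounded open convex set $\mathcal C\subset\mathbb R^n$, with $n\ge2$. We view it as the set of rays $[x]$ of the open cone $K\subset\mathbb R^{n+1}$ over $\mathcal C\times\{1\}$. Let $K^*$ be the cone of nonzero linear forms that are nonnegative, hence positive, on $K$. The Hilbert distance and its Finsler norm are

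$$
d(x,y)=\frac12\max_{\eta,\eta'\in K^*}\ln\frac{\eta(x)\eta'(y)}{\eta(y)\eta'(x)},\qquad
F(x,v)=\frac12\max_{\eta,\eta'\in K^*}\Big(\frac{\eta(v)}{\eta(x)}-\frac{\eta'(v)}{\eta'(x)}\Big). \tag{1}
$$

Here $v\in\mathbb R^{n+1}$ stands for the velocity of $[x+\tau v]$ at $\tau=0$. The Hilbert measure $\mu$ is the Hausdorff measure $\mathcal H^n$ of $d$. Its density is $\omega_n$, the volume of the Euclidean unit ball, divided by the volume of the unit ball of $F$. As in [CV1], the bottom of the spectrum is

$$\lambda_1(\mathcal C)=\inf\ \int\|df\|^2\,d\mu\Big/\int f^2\,d\mu ,$$

over nonzero Lipschitz functions with compact support, where $\|\cdot\|$ is dual to $F$.

Our chains are integral currents [AK], and the reader may think of Lipschitz chains with integer coefficients. The mass $\mathbf M$ is the Hausdorff measure counted with multiplicity. For a compactly supported $k$-cycle $Z$, put

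$$\operatorname{Fill}(Z)=\inf\{\mathbf M(T):\partial T=Z\},\qquad FV_k(V)=\sup\{\operatorname{Fill}(Z):\mathbf M(Z)\le V\}.$$

We write $a\lesssim b$ when $a\le cb$ with $c$ **depending only on $n$**, and $a\asymp b$ when $a\lesssim b\lesssim a$.

For $1\le m\le n$, let $R_m=R_m(\mathcal C)\in[0,\infty]$ be the supremum of the $R\ge0$ for which there are $v_0,\dots,v_m\in K$ and $\eta_0,\dots,\eta_m\in K^*$ with

$$\eta_i(v_i)=1,\qquad \eta_i(v_j)\le e^{-R}\quad(i\ne j). \tag{2}$$

This is a projective invariant, and it is nonincreasing in $m$. When $m=n$ and $R$ is large, the $v_i$ span a simplex inside $\mathcal C$ and the $\eta_i$ cut out a simplex containing $\mathcal C$. Condition (2) then says that these two simplices nearly coincide.

**Theorem 2.** *For every convex domain of $\mathbb R^n$, every $1\le k\le n-1$ and every $V>0$,*

$$FV_k(V)\ \asymp\ V\cdot\min\big(V^{1/k},\,1+R_{k+1}\big).$$

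A *limit* of $\mathcal C$ is a convex domain that is a Hausdorff limit of projective images of $\mathcal C$. An open simplex is *properly embedded* in a domain if it lies in the domain and its boundary lies in the boundary of the domain. The *rank* $r(\mathcal C)$ is the largest dimension of a simplex properly embedded in a limit of $\mathcal C$.

**Theorem 3.** *For every convex domain of $\mathbb R^n$ and every $1\le k\le n-1$:*

1. *if $k<r(\mathcal C)$, then $FV_k(V)\asymp V^{(k+1)/k}$;*
2. *if $k\ge r(\mathcal C)$, then $FV_k(V)$ is bounded by a linear function of $V$.*

**Remark.** Balls of a properly embedded simplex are balls of a normed space. So $r(\mathcal C)$ is at most the asymptotic rank, and Theorem 3 gives the conjecture for that notion too. If $\mathcal C$ covers a closed projective manifold, all its limits are projectively equivalent to it [Bz]. The rank is then the largest dimension of a simplex properly embedded in $\mathcal C$ itself.

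**Theorem 4.** *For every convex domain of $\mathbb R^n$,*

$$\lambda_1(\mathcal C)\asymp(1+R_n)^{-2}.$$

*In particular, $\lambda_1(\mathcal C)=0$ if and only if an $n$-simplex is a limit of $\mathcal C$.*

A precedent for our volume estimate is the study of ideal triangles by Colbois, Vernicos and P. Verovic [CVV]. They compare a domain with John's ellipse and with circumscribed polygons, whose measure they compute in logarithmic coordinates, where a corner becomes a half-strip. The first part uses related devices. Comparison with a circumscribed simplex in the dual space bounds the volume of projective simplices, and John's ellipsoid provides good coverings. The second part relates $R_m$ to the rank, and the third proves the theorems. In the appendix we show that the conjecture fails for some proper CAT(0) spaces.

## 1. Preliminaries

### 1.1. Elementary facts

We write $x\le y$ when $y-x\in\overline K$. Recall that $d$ is complete, that segments are geodesics and that balls are convex. The following facts are read off from (1).

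- **(a)** If $x,y\in K$ have last coordinate $1$, then $x\le e^{2d(x,y)}y$.
- **(b)** If $0\le v\le\varepsilon x$, then $F(x,v)\le\varepsilon/2$.
- **(c)** Let $P$ be a map from a metric space to $K$. If $\ln(\eta\circ P)$ is $\Lambda$-Lipschitz for every $\eta\in K^*$, then $[P]$ is $\Lambda$-Lipschitz.

By John's theorem, every convex body $Q\subset\mathbb R^m$ satisfies $e+E\subset Q\subset e+mE$ for some point $e$ and some centred ellipsoid $E$. If $Q$ is centred and symmetric, its John ellipsoid satisfies $E\subset Q\subset\sqrt m\,E$. Thus $F$ is within a factor $\sqrt n$ of a continuous Riemannian metric. All the usual masses therefore agree up to $\asymp$, and so do the usual forms of the area and coarea formulas.

Let $B$ be the open Euclidean unit ball. We use Benzécri's normalization [Bz]: given $p\in\mathcal C$, some projective map sends $p$ to $0$ and $\mathcal C$ to a domain lying between $B$ and $b_nB$, where $b_n$ depends only on $n$. It implies that balls of radius $1$ have measure $\gtrsim1$, so that $\mu(\mathcal C)=\infty$.

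**Lemma 5.** *Let $P:\mathcal C\to K$ satisfy the hypothesis of (c) with $\Lambda\ge2$. Let $Z$ be a compactly supported $k$-cycle with $d(x,P(x))\le D$ on its support. Then*

$$\operatorname{Fill}\big(Z-[P]_\#Z\big)\lesssim\Lambda^kD\,\mathbf M(Z).$$

*Proof.* Represent the points of $\mathcal C$ by vectors with last coordinate $1$, and put $H_\tau(x)=(1-\tau)x+\tau P(x)$ for $\tau\in[0,1]$. By (a), $\ln\eta(x)$ is $2$-Lipschitz in $x$. Hence $\ln(\eta\circ H_\tau)$ is $\Lambda$-Lipschitz, and so is $[H_\tau]$.

For $x$ in the support of $Z$, the path $\tau\mapsto[H_\tau(x)]$ runs monotonically along a segment of length at most $D$. The area formula applied to $[H]_\#([0,1]\times Z)$ gives the result. ∎

Taking $P$ constant gives the *cone inequality*

$$\operatorname{Fill}(Z)\lesssim\operatorname{diam}(\operatorname{spt}Z)\,\mathbf M(Z)\qquad(k\ge1). \tag{3}$$

### 1.2. Estimating volume by comparison with a simplex

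The next estimate improves the obvious bound $D^m$ by a full power of $D$.

**Proposition 6.** *Let $2\le m\le n$. Let $S$ be a projective $m$-simplex whose vertices lie in $\mathcal C$, at mutual distances at most $D$. Then*

$$\mathcal H^m(S)\lesssim R_m\,D^{m-1}.$$

*Proof.* We may assume $R_m<\infty$. Let $x_0,\dots,x_m\in K$ represent the vertices, and let $W$ be their span. Since $W$ meets the open cone $K$, every linear form on $W$ that is positive on $K\cap W$ extends to an element of $K^*$, by the Hahn–Banach theorem. Put

$$Q=\big\{(\eta(x_1),\dots,\eta(x_m)):\ \eta\in K^*,\ \eta(x_0)=1\big\}.$$

This convex body is the dual of the section of $\mathcal C$ by $W$. It lies in the orthant $(0,\infty)^m$, which is the simplex dual to $S$. Let $A\subset\mathbb R^m$ be its image under the coordinatewise logarithm.

**Step 1: $\mathcal H^m(S)\lesssim\operatorname{vol}(A)$.**

Parametrize $S$ by $[x_0+\sum t_ix_i]$ with $t\in(0,\infty)^m$. By (1), the norm of a vector $v$ at $t$ is half the oscillation of $y\mapsto y\cdot v$ on the convex body

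$$Q_t=\{q/(1+q\cdot t):q\in Q\}.$$

If $e+E\subset Q_t\subset e+mE$, then the unit ball of this norm contains $E^\circ/m$, where $E^\circ$ is the polar ellipsoid. Since $\operatorname{vol}(E)\operatorname{vol}(E^\circ)=\omega_m^2$, the density of $\mathcal H^m$ at $t$ is $\lesssim\operatorname{vol}(Q_t)$.

The map $q\mapsto q/(1+q\cdot t)$ has Jacobian $(1+q\cdot t)^{-m-1}$. Therefore

$$
\mathcal H^m(S)\lesssim\int_Q\int_{(0,\infty)^m}\frac{dt\,dq}{(1+q\cdot t)^{m+1}}
=\frac1{m!}\int_Q\frac{dq}{q_1\cdots q_m}=\frac{\operatorname{vol}(A)}{m!}.
$$

**Step 2: $A$ is covered by $m+1$ strips.**

Let $e_1,\dots,e_m$ be the canonical basis, and put $e_0=-(e_1+\dots+e_m)$. Translating by $\rho e_i$ amounts to multiplying the homogeneous coordinate $\eta(x_i)$ by $e^\rho$ and leaving the others unchanged. Since $K^*$ is convex, every line directed by some $e_i$ meets $A$ in an interval.

Let $\rho>0$ and $u\in A$, and suppose that $u+\rho e_i\in A$ for all $i=0,\dots,m$. Put $u_0=0$. There are then forms $\eta^i\in K^*$ with $\eta^i(x_j)=e^{u_j+\rho\delta_{ij}}$. The vectors $v_j=e^{-u_j}x_j$ and the forms $\eta_i=e^{-\rho}\eta^i$ satisfy (2) with $R=\rho$. Hence $\rho\le R_m$.

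Consequently, for $\rho>R_m$, the set $A$ is the union of the sets

$$A_i=\{u\in A:\ u+\rho e_i\notin A\},\qquad 0\le i\le m.$$

Each line directed by $e_i$ meets $A_i$ in a set of parameter length at most $\rho$.

By (1), each function $u_j-u_l$, for $0\le j,l\le m$, has oscillation at most $2D$ on $A$. For $i\ge1$, Fubini's theorem gives $\operatorname{vol}(A_i)\le\rho(2D)^{m-1}$. For $i=0$, the same bound follows in the unimodular coordinates $(u_1,u_2-u_1,\dots,u_m-u_1)$. Letting $\rho$ decrease to $R_m$, we obtain

$$\operatorname{vol}(A)\le(m+1)\,R_m\,(2D)^{m-1}.\qquad∎$$

**Remark.** The identity in Step 1 is an instance of D. Faifman's duality for Funk volumes [Fa]. A. Tamburelli [Ta] also uses logarithmic coordinates, to bound the volume of top-dimensional simplices in irreducible divisible domains.

### 1.3. Coverings obtained from John's ellipsoid

A metric space has *finite Nagata dimension* if there are $N$ and $c$ with the following property. For each $s>0$, the space is covered by sets of diameter at most $cs$, and any set of diameter at most $s$ meets at most $N$ of them. U. Lang and T. Schlichenmaier [LS] proved that homogeneous Hadamard manifolds have this property.

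**Lemma 7.** *There are $N$ and $a$, depending only on $n$, with the following property. For every $s\ge1$, the domain $\mathcal C$ has a covering $(U_\alpha)$ by sets of diameter at most $as$ such that every ball of radius $s$ meets at most $N$ of them.*

*Proof.* For $x\in K$, consider the symmetric convex body $I_x=\{v:-x\le v\le x\}$ and its John ellipsoid $E_x$. We have $I_x\subset cI_y$ if and only if $x\le cy$.

For centred symmetric convex bodies, put

$$\delta(I,I')=\inf\{\ln(cc'):\ I\subset cI',\ I'\subset c'I\}.$$

Then $\delta(I_x,I_y)=2d(x,y)$ by (1), and John's theorem gives

$$|\delta(E_x,E_y)-2d(x,y)|\le\ln(n+1).$$

Centred ellipsoids up to homothety form the symmetric space $SL_{n+1}(\mathbb R)/SO(n+1)$. On this space $\delta$ is an invariant Finsler distance, so it is bi-Lipschitz to the Riemannian one. Take the covering given by [LS] for $\delta$ at scale $4s+\ln(n+1)$, and pull it back by $[x]\mapsto E_x$. ∎

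## 2. Characterization of the rank by inscribed and circumscribed simplices

**Proposition 8.** *We have $R_m(\mathcal C)=\infty$ if and only if $m\le r(\mathcal C)$.*

*Proof.* As $R_m$ is nonincreasing in $m$, it suffices to show that $R_m=\infty$ exactly when some limit of $\mathcal C$ contains a properly embedded $m$-simplex.

Suppose that $R_m=\infty$, and take a sequence of solutions of (2) with $R\to\infty$. For each of them, apply Benzécri's normalization at the point $x=\sum v_i$, lifted to a linear map that sends $x$ to $(0,1)$. The $v_i$ remain bounded, because $0\le v_i\le x$. The $\eta_i$ remain bounded, because $\eta_i(x)\le m+1$ and they are positive on $B\times\{1\}$.

A subsequence therefore converges to a limit $\mathcal C_\infty$, with cone $K_\infty$, and to vectors $v_i\in\overline K_\infty$ and forms $\eta_i\in K_\infty^*$ such that

$$\eta_i(v_j)=\delta_{ij},\qquad \textstyle\sum v_i\in K_\infty.$$

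The $v_i$ are linearly independent, and the open simplex they span lies in $\mathcal C_\infty$. Its facets lie in the supporting hyperplanes $\ker\eta_i$, so it is properly embedded.

Conversely, suppose that a limit $\mathcal C_\infty=\lim\mathcal C_l$ contains a properly embedded simplex with vertices $v_0,\dots,v_m\in\overline K_\infty$. The facet opposite $v_i$ is a convex subset of the boundary, so some $\eta_i\in K^*_\infty$ vanishes on it. Since $x=\sum v_j$ belongs to $K_\infty$, we may normalize so that $\eta_i(v_i)=1$.

Let $\eta$ be the last coordinate and let $\varepsilon>0$. For $l$ large, the vectors $v_i+\varepsilon x$ lie in the cone of $\mathcal C_l$, and the forms $\eta_i+\varepsilon\eta$ lie in its dual. Their pairings are $\delta_{ij}+O(\varepsilon)$. As $R_m(\mathcal C_l)=R_m(\mathcal C)$, letting $\varepsilon\to0$ gives $R_m(\mathcal C)=\infty$. ∎

Theorem 3 follows from Theorem 2 and this proposition. A properly embedded $n$-simplex is open and closed in the domain, hence equal to it. So the last assertion of Theorem 4 follows from the first.

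## 3. Bounds on filling volumes

In this part $m=k+1$ and $\rho_0=2\ln(n+1)$.

### 3.1. The lower bound

Suppose that $\rho_0\le\rho<R_m/2$, and choose a solution of (2) with $R=2\rho$. Define $\iota:\mathbb R^m\to\mathcal C$ and $\pi:\mathcal C\to\mathbb R^m$ by

$$\iota(t)=\Big[v_0+\sum_{i\ge1}e^{t_i}v_i\Big],\qquad
\pi(x)=\Big(\ln\frac{\eta_i(x)}{\eta_0(x)}\Big)_{1\le i\le m}.$$

For the sup norm on $\mathbb R^m$, the map $\iota$ is $1$-Lipschitz by (c), and $\pi$ is $2$-Lipschitz by (1).

Let $J=[-\rho,\rho]^m$ and $J'=(-\rho/2,\rho/2)^m$. For $t\in J$, with $t_0=0$, we have

$$e^{t_i}\le\sum_je^{t_j}\eta_i(v_j)\le(m+1)e^{t_i}.$$

Hence $\|\pi\iota(t)-t\|_\infty\le\ln(m+1)\le\rho/2$ on $J$. A linear homotopy to the identity shows that

$$\pi\circ\iota:J\to\mathbb R^m\ \text{ has degree }1\text{ over }J'. \tag{4}$$

*Proof of the lower bound in Theorem 2.* We first construct, whenever $0<\rho\le\rho_0$ or $\rho_0<\rho<R_m/2$, a $k$-cycle $Z_\rho$ such that

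$$\mathbf M(Z_\rho)\lesssim\rho^k,\qquad \operatorname{Fill}(qZ_\rho)\gtrsim q\rho^{k+1}\quad\text{for all integers }q\ge1. \tag{5}$$

In the second range, take $Z_\rho=\iota_\#\partial J$. Let $T$ fill $qZ_\rho$. An $m$-cycle of finite mass in $\mathbb R^m$ is zero, so $\pi_\#T=q(\pi\iota)_\#J$. By (4), this current has multiplicity $q$ on $J'$, which gives (5).

In the first range, place $\mathcal C$ between $B$ and $nB$ by an affine map. Monotonicity of $F$ under inclusion gives

$$F(p,v)\ge|v|/n\ \text{ on }\mathcal C,\qquad F(p,v)\le2|v|\ \text{ on }\tfrac12\overline B. \tag{6}$$

Take for $Z_\rho$ the sphere of radius $\min(\rho,\frac12)$ in $\mathbb R^m\subset\mathbb R^n$. The same argument applies, with the orthogonal projection onto $\mathbb R^m$ in place of $\pi$.

Now let $V>0$, and put $\rho=c\min(V^{1/k},1+R_m)$, where $c\le1/4$ depends only on $n$. Then $\rho$ lies in one of the two ranges. If $c$ is small enough, we also have $\mathbf M(Z_\rho)\le V$. With $q=\lfloor V/\mathbf M(Z_\rho)\rfloor\gtrsim V/\rho^k$, the cycle $qZ_\rho$ shows that $FV_k(V)\gtrsim V\rho$. ∎

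### 3.2. The upper bound

The key is a random map that moves points by a controlled amount and, on average, contracts $m$-dimensional volume.

**Lemma 9.** *For every $s\ge1$ there is a random map $P:\mathcal C\to K$ such that:*

1. *$P$ satisfies the hypothesis of (c) with $\Lambda\lesssim1$;*
2. *$d(x,P(x))\lesssim s$ for all $x$;*
3. *for every integral $m$-current $T$,*
$$\mathbb E\,\mathbf M([P]_\#T)\lesssim\frac{1+R_m}{s}\,\mathbf M(T).$$

Approximating the identity through a Nagata covering is a standard technique [LS, BWY]. The averaging is in the spirit of Federer and Fleming [FF], and the random shifts resemble those of [MPX]. The gain in assertion 3 comes from Proposition 6. We first show how the lemma gives the theorem.

*Proof of the upper bound in Theorem 2.* Wenger [W1] proved the following. If a complete metric space satisfies cone inequalities in dimensions $1,\dots,k$, then $\operatorname{Fill}(Z)\le c\,\mathbf M(Z)^{(k+1)/k}$ for all $k$-cycles, where $c$ depends only on $k$ and the cone constants. By (3), we get $FV_k(V)\lesssim V^{(k+1)/k}$.

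It remains to prove that $\operatorname{Fill}(Z)\lesssim(1+R_m)\mathbf M(Z)$ when $R_m$ is finite. Choose $s=c(1+R_m)$, with $c\ge1$ depending only on $n$ and so large that the expectation in Lemma 9 is at most $\frac12\mathbf M(T)$.

Let $T$ be any filling of $Z$. Some value of $P$ satisfies $\mathbf M([P]_\#T)\le\frac12\mathbf M(T)$. Since $[P]_\#T$ fills $[P]_\#Z$, Lemma 5 gives

$$\operatorname{Fill}(Z)\le c's\,\mathbf M(Z)+\tfrac12\mathbf M(T),$$

with $c'$ depending only on $n$. We take the infimum over $T$, which is finite by (3), and obtain $\operatorname{Fill}(Z)\le2c's\,\mathbf M(Z)$. ∎

*Proof of Lemma 9.* The proof has three steps.

**Step 1: construction.**

Take the covering of Lemma 7 and discard its empty members. It is locally finite, hence countable. Choose a point $x_\alpha$ in each $U_\alpha$, represented by a vector with last coordinate $1$. Put

$$\theta_\alpha(x)=\max\big(0,\ s-d(x,U_\alpha)\big),\qquad L=4a+5.$$

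Let the $\xi_\alpha$ be independent random variables, uniform in $[0,s]$. Define

$$y_\alpha(x)=e^{\xi_\alpha}\big(e^{L\theta_\alpha(x)}-1\big)x_\alpha,\qquad P(x)=\sum_\alpha y_\alpha(x).$$

Call $\alpha$ *active* at $x$ if $\theta_\alpha(x)>0$. At least one and at most $N$ indices are active, and the corresponding points $x_\alpha$ lie in the closed ball of centre $x$ and radius $(a+1)s$. This ball is convex, so it contains $[P(x)]$. This proves assertion 2.

**Step 2: the differential.**

Put $z_\alpha=e^{\xi_\alpha}x_\alpha$. Given $x$, choose $\beta$ with $x\in U_\beta$, so that $\theta_\beta(x)=s$. Then

$$P(x)\ge(e^{Ls}-1)x_\beta\ge e^{(4a+4)s}x_\beta.$$

If $\alpha$ is active, then $d(x_\alpha,x_\beta)\le(2a+1)s$. By (a), it follows that $z_\alpha\le e^{(4a+3)s}x_\beta$. Thus

$$0\le y_\alpha\le P,\qquad 0\le z_\alpha\le e^{-s}P. \tag{7}$$

The map $P$ is locally Lipschitz. Almost everywhere on any rectifiable set, its tangential differential is

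$$dP=L\sum_{\alpha\text{ active}}d\theta_\alpha\otimes(y_\alpha+z_\alpha). \tag{8}$$

Indeed, $d\theta_\alpha$ vanishes almost everywhere on $\{\theta_\alpha=0\}$.

The $\theta_\alpha$ are $1$-Lipschitz. Applying (7) and (8) along segments shows that $\ln(\eta\circ P)$ is $L(N+1)$-Lipschitz for every $\eta\in K^*$. This proves assertion 1.

**Step 3: the expected Jacobian.**

Regard $y_\alpha$ and $z_\alpha$ as tangent vectors at $[P]$, as in (1). By (b) and (7), their norms are at most $1/2$ and $e^{-s}/2$ respectively.

For a set $I$ of $m$ active indices, let $j_I$ be the Hilbert $m$-volume of the parallelotope spanned by the $y_\alpha$, $\alpha\in I$. Expanding the $m$-th exterior power of (8), we find that the tangential Jacobian of $[P]$ along $T$ satisfies

$$\operatorname{Jac}[P]\lesssim e^{-s}+\sum_Ij_I . \tag{9}$$

The sum has at most $2^N$ terms.

Fix $x$ and $I$, and fix the $\xi_\alpha$ for $\alpha\notin I$. Put $y=\sum_{\alpha\notin I}y_\alpha$. If $y$ and the $x_\alpha$, $\alpha\in I$, are linearly dependent, in particular if $y=0$, then $j_I=0$.

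Otherwise these vectors span a projective $m$-simplex $S$, whose vertices lie in the closed ball of centre $x$ and radius $(a+1)s$. The map

$$(\xi_\alpha)_{\alpha\in I}\longmapsto[P(x)]=\Big[y+\sum_{\alpha\in I}y_\alpha\Big]$$

sends $[0,s]^m$ injectively into $S$. Since $\partial P/\partial\xi_\alpha=y_\alpha$, its Jacobian is exactly $j_I$. By Proposition 6,

$$\frac1{s^m}\int_{[0,s]^m}j_I\,d\xi\ \le\ \frac{\mathcal H^m(S)}{s^m}\ \lesssim\ \frac{R_m}{s}.$$

Averaging over the remaining variables and using (9), we get $\mathbb E\operatorname{Jac}[P]\lesssim(1+R_m)/s$. The area formula and Fubini's theorem give assertion 3. ∎

### 3.3. The bottom of the spectrum

*Proof of Theorem 4.* For the lower bound we may assume $R_n<\infty$, and we follow Cheeger's classical argument.

Let $U$ be a smooth, relatively compact open subset of $\mathcal C$. Two fillings of $\partial U$ differ by a constant multiple of $\mathcal C$, and $\mathcal C$ has infinite mass. So $U$ is the only filling of $\partial U$, and Theorem 2 gives

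$$\mu(U)\lesssim(1+R_n)\,\mathcal H^{n-1}(\partial U).$$

Let $f$ be smooth with compact support. By Sard's theorem and the coarea formula,

$$\int f^2d\mu=\int_0^\infty\mu(f^2>t)\,dt\ \lesssim\ (1+R_n)\int|f|\,\|df\|\,d\mu .$$

The Cauchy–Schwarz inequality and an approximation of Lipschitz functions by smooth ones give $\lambda_1\gtrsim(1+R_n)^{-2}$.

For the upper bound, (6) and a bump function supported in $\frac12B$ first give $\lambda_1\lesssim1$. This settles the case $R_n\le2\rho_0$.

Otherwise let $\rho_0\le\rho<R_n/2$, and take the maps $\iota$ and $\pi$ of Section 3.1 with $m=n$. The matrix $(\eta_i(v_j))$ is strictly diagonally dominant, so the $\eta_i$ form a basis and $\pi$ is injective. By (4), it follows that

$$J'\subset\pi(\mathcal C),\qquad \pi^{-1}(J')\subset\iota(J).$$

Consider $f=\max(0,\ \rho/2-\|\pi\|_\infty)$. It is $2$-Lipschitz, and it is supported in the compact set $\iota(J)$, whose measure is $\lesssim\rho^n$. The set $\{f\ge\rho/4\}$ is mapped by $\pi$ onto a cube of side $\rho/2$, so its measure is $\gtrsim\rho^n$. Hence $\lambda_1\lesssim\rho^{-2}$, and we let $\rho$ tend to $R_n/2$. ∎

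**Remark (open questions).** Our argument uses the projective structure twice, in Proposition 6 and in Lemma 7.

1. It does not decide Gromov's original conjecture for cocompact CAT(0) spaces. The spaces of the appendix are not cocompact.
2. We treat homological fillings only, and leave aside the filling of spheres by balls.
3. We do not know the best constants in Theorem 4, or how they grow with $n$.

## Appendix. A CAT(0) space without isoperimetric gap

The *asymptotic rank* of a space is the supremum of the $m$ for which the unit ball of some $m$-dimensional normed space is a Gromov–Hausdorff limit of subsets rescaled by factors tending to $0$ (see [W2]). The next example, which we have not seen in the literature, shows that a bound on this rank does not by itself give a linear inequality.

**Example 10.** *For each $k\ge2$ there is a proper CAT(0) space of asymptotic rank at most $2$ whose $k$-cycles satisfy no linear isoperimetric inequality.*

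*Proof.* By residual finiteness, for each integer $j\ge1$ there is a closed oriented hyperbolic $k$-manifold with systole at least $2\pi j$. Let $Y_j$ be this manifold with distances divided by $j$. It is negatively curved and has no closed geodesic shorter than $2\pi$, so it is CAT(1) [BH, II.4.16].

Let $X_j$ be the closed ball of radius $j$ about the apex in the Euclidean cone over $Y_j$. It is compact and CAT(0) [BH, II.3.14]. Attach each $X_j$ by its apex to the point $j$ of the ray $[0,\infty)$. The resulting space $X$ is proper and CAT(0).

Let $Z_j$ be the outer boundary of $X_j$. The space $X$ retracts onto $X_j$ by a $1$-Lipschitz map. In $X_j$, the constancy theorem shows that the only filling of $Z_j$ is the whole cone. Hence

$$\operatorname{Fill}(Z_j)=\frac{j}{k+1}\,\mathbf M(Z_j),$$

and no linear inequality holds.

To bound the rank, let $q\in X_j$ lie at distance $t>0$ from the apex. On the ball $B(q,t/2)$, the radial coordinate lies in $[t/2,3t/2]$. The angle with $q$ is at most $\pi/6$, whereas $Y_j$ has injectivity radius at least $\pi$. So this ball embeds, with a universal bi-Lipschitz constant, in $\mathbb R\times H$. Here $H$ is a real hyperbolic space of curvature $-(j/t)^2\le-1$.

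When we rescale by factors tending to $0$, every ultralimit of such balls therefore embeds in the product of a line and a real tree. Compact subsets of such a product have topological dimension at most $2$.

Suppose that a three-dimensional normed ball embeds isometrically in an ultralimit of rescalings of $X$. The limit of the ray is closed and at most one-dimensional, so some point of the ball lies outside it. A small neighbourhood of that point lies in an ultralimit of balls $B(q,t/2)$ as above. This neighbourhood has dimension $3$, a contradiction. ∎
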